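\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ud}{\,\mathrm{d}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{The KdV Equation with Arbitrarily Many Interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The linear and nonlinear Korteweg-de Vries (KdV) equations are studied on the line, with a dispersion coefficient that is measurable and lies between two positive constants. No regularity, periodicity or behavior at infinity is assumed. We construct a transform pair that solves the linear problem and show that the spectrum is simple and purely absolutely continuous. Solutions decay like $|t|^{-1/3}$ and satisfy the Strichartz, smoothing and maximal estimates of a homogeneous medium. We then prove that the nonlinear equation is globally well posed in $L^2(\RR)$. All constants depend only on the two bounds for the coefficient. In a layered medium they are independent of the number and the position of the interfaces.
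\end{abstract}

\section{Introduction}

A composite medium consists of homogeneous layers joined at interfaces. For the linear Korteweg-de Vries (KdV) equation
\begin{equation}\label{LKdV}
q_t=\sigma(x)q_{xxx},\qquad -\infty<x<\infty,
\end{equation}
Deconinck, Sheils and Smith~\cite{DSS} used the Fokas Method to obtain solution formulas when $\sigma$ has one jump, as a step toward understanding the nonlinear dynamics. Later work treats the linear equation on metric graphs~\cite{MNS,Smith}, local well-posedness of the nonlinear equation on star graphs~\cite{Cav,CM}, and control problems on an interval with finitely many jumps~\cite{Crepeau,Loyola}. For second-order dissipative equations, variable coefficients have been reached as a limit of many interfaces~\cite{FD}. This leaves a basic question: how much of the theory of the KdV equation survives in an arbitrary medium?

For the Schr\"odinger equation the answer depends on the total variation of the coefficient. Dispersive decay is known for finitely many jumps~\cite{Banica} and for small variation~\cite{BIZ}, and Strichartz estimates are known for finite variation~\cite{BP}. For general bounded coefficients these estimates are false~\cite{BP,CZ}.

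For the KdV equation with constant coefficients, the linear estimates are collected in~\cite{KPV}. Global well-posedness in $L^2$ is due to Bourgain~\cite{Bourgain}, and integrability extends it to $H^{-1}$~\cite{KV}. The variable-coefficient theory on the line assumes a smooth leading coefficient~\cite{Akhunov,CKS,IL,MTZ}. For instance, Molinet, Talhouk and Zaiter~\cite{MTZ} prove local well-posedness in $H^s$, $s>1/2$, when that coefficient has at least four bounded derivatives, and they announce an extension to $s\geq0$.

In this paper the only assumption is that $\sigma$ is measurable and
\begin{equation}\label{bounds}
\Lambda^{-1}\leq\sigma(x)\leq\Lambda .
\end{equation}
We consider~\eqref{LKdV} together with
\begin{equation}\label{KdV}
q_t=\sigma(x)\left(q_{xxx}+6qq_x\right),
\end{equation}
and prove the following, with constants that depend only on $\Lambda$.
\begin{enumerate}
\item Equation~\eqref{LKdV} is diagonalized by a transform pair with one generalized eigenfunction for each frequency. The spectrum is purely absolutely continuous (Proposition~\ref{prop:transform}).
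\item The fundamental solution of~\eqref{LKdV} has the bound satisfied by the Airy kernel,
$$|K_t(x,y)|\leq C|t|^{-1/3}\left(1+|x-y|\,|t|^{-1/3}\right)^{-1/4}.$$
Strichartz, smoothing and maximal estimates hold globally in time and without loss of derivatives (Proposition~\ref{prop:decay}).
\item Equation~\eqref{KdV} is globally well posed in $L^2(\RR)$, for real data of any size (Proposition~\ref{prop:gwp}).
\end{enumerate}
Negative $\sigma$ is covered by reversing time. Layers with independent dispersive and nonlinear coefficients are covered by a change of variable, see Example~3. Coefficients that change sign, which also appear in~\cite{DSS}, are not treated here.

\section{Background}

This section explains why such results can hold. Nothing in it is used in the proofs.

In a homogeneous layer, $e^{ikx-i\lambda t}$ solves~\eqref{LKdV} when $\sigma k^3=\lambda$. For real $\lambda\neq0$ only one root $k$ is real, and the other two describe boundary layers. Thus an interface has no propagating mode into which it can reflect a wave. Reflection is the mechanism that traps waves in second-order problems. In Section~\ref{sec:transform} we show that it is absent for every $\sigma$ satisfying~\eqref{bounds}. The tool is Kato's weighted identity~\cite{Kato}, used with exponential weights as in Combes and Thomas~\cite{CT}.

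Transmission alone does not give decay. Different frequencies must also separate, so the time a wave needs to cross an interval must vary with $\lambda$. We compare this time with the trace of the resolvent of the \emph{cubic string}
\begin{equation}\label{string}
\sigma u'''=-zu\quad\mbox{on }[a,b],\qquad u(a)=u'(a)=u(b)=0.
\end{equation}
This problem is not self-adjoint, but its eigenvalues $z_n$ are positive. Lundmark and Szmigielski~\cite{LS} derived this from the Gantmacher-Krein theory of oscillatory kernels, in their work on the Degasperis-Procesi equation. Up to a boundary correction, the travel time turns out to be $\sum 2z_n/(z_n^2+\lambda^2)$. Each term decreases with $|\lambda|$, whatever the medium.

The usual proof of $L^2$ well-posedness uses the conservation of both wave number and frequency to rule out three-wave resonances. In an inhomogeneous medium only the frequency is conserved. However, three nonzero frequencies that sum to zero cannot all have the same modulus. Hence two of the three waves travel at different speeds and cross each other only once. We show that this recovers the derivative in the nonlinearity. Bilinear estimates have been derived from densities and fluxes before, notably in~\cite{IT,PV}. Here that idea is implemented with norms defined by the rays of the medium.

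\section{Notation and Set-Up}

Let $\rho=1/\sigma$ and $\jb{x}=(1+x^2)^{1/2}$, and let $\|\cdot\|$ denote the $L^2$ norm. We write $A\lesssim B$ if $A\leq CB$, where $C$ depends only on $\Lambda$ and on the order of any derivatives taken. We write $A\approx B$ if $A\lesssim B\lesssim A$.

The operator $\cA=i\sigma\partial_x^3$ with domain $H^3(\RR)$ is self-adjoint in $L^2(\rho\ud x)$, because $i\partial_x^3$ is self-adjoint in $L^2(\mathrm{d}x)$. The solution of~\eqref{LKdV} is $U(t)q_0$, where $U(t)=e^{-it\cA}$. For piecewise constant $\sigma$, this domain imposes the continuity of $q$, $q_x$ and $q_{xx}$ at each interface, as in~\cite[Example~2]{DSS}.

Define
$$L_\lambda=-\partial_x^3-i\lambda\rho ,$$
and let $G_\pm(x,y;\lambda)$ be the kernel of $L_\lambda^{-1}$ for $\pm\Im\lambda>0$. Then $L_\lambda^{-1}\rho=(i\cA-i\lambda)^{-1}$ and
\begin{equation}\label{sym}
G_-(x,y;\bar\lambda)=-\overline{G_+(y,x;\lambda)},\qquad G_\pm(x,y;-\bar\lambda)=\overline{G_\pm(x,y;\lambda)}.
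\end{equation}
The change of variables $(x,t)\to(Nx,N^3t)$ replaces $\sigma(x)$ by $\sigma(x/N)$ and $\lambda$ by $\lambda/N^3$, and it preserves~\eqref{bounds}. By this \emph{scaling} and~\eqref{sym}, an estimate at a real frequency $\lambda\neq0$ only has to be proved at $\lambda=1$.

Solutions of~\eqref{LKdV} satisfy the local relation $(\rho|q|^2)_t+[q,q]_x=0$, where
$$[u,v]=u'\bar v'-u''\bar v-u\bar v''.$$
If $\lambda$ is real and $L_\lambda u=L_\lambda v=0$, then $[u,v]$ does not depend on $x$. It is a Hermitian form on the space of such solutions, with two positive directions and one negative direction.

Let $\Omega$ be $\RR$ or an interval of length at least $1$. The interpolation inequality for intermediate derivatives gives
\begin{equation}\label{elliptic}
\|v\|_{H^3(\Omega)}\lesssim\|v\|_{L^2(\Omega)}+\|L_\lambda v\|_{L^2(\Omega)},\qquad|\lambda|\leq2.
\end{equation}
If $v\in H^3(\Omega)$ vanishes at the end points of $\Omega$, then $\int\bar vL_1v=\int v''\bar v'-i\int\rho|v|^2$. Hence $\|v\|^2\lesssim\|v\|_{H^3}(\|v'\|+\|L_1v\|)$, and~\eqref{elliptic} gives
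\begin{equation}\label{coercive}
\|v\|_{H^3(\Omega)}\lesssim\|v'\|_{L^2(\Omega)}+\|L_1v\|_{L^2(\Omega)}.
\end{equation}

\section{Construction of the Transform}\label{sec:transform}

We begin by continuing the Green's functions across the real axis. Derivatives of kernels are always taken off the diagonal.

\begin{lemma}\label{lem:green}
For each sufficiently small $\kappa>0$ there is $r=r(\kappa,\Lambda)>0$ such that the following hold for $|\lambda-1|<r$, with constants depending on $\kappa$ and $\Lambda$.
\begin{enumerate}
\item The kernels $G_\pm$ extend analytically to this disk, are continuous in $(x,y)$, and satisfy
\begin{equation}\label{Gbound}
|\partial_x^j\partial_y^lG_\pm(x,y;\lambda)|\lesssim e^{\pm\zeta(x-y)},\qquad j\leq2,\quad l\leq1,\quad\zeta\in\{\kappa,2\kappa\}.
\end{equation}
\item Let $I=[a,b]$ with $b-a\geq1$. With the boundary conditions in~\eqref{string}, $L_\lambda$ has a Green's function $G_I$, and
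$\int_I|G_I(y,y;\lambda)-G_+(y,y;\lambda)|\ud y\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:green}]
Let $L^\zeta_\lambda=e^{-\zeta x}L_\lambda e^{\zeta x}=-(\partial_x+\zeta)^3-i\lambda\rho$. Take small $\zeta,\eta\geq0$, not both zero. Let $v\in H^3(\RR)$, or let $v\in H^3(I)$ satisfy the boundary conditions, and put $f=L^\zeta_{1+i\eta}v$. Integration by parts gives
$$\Re\int f\bar v=\tfrac12|v'(b)|^2+3\zeta\|v'\|^2-\zeta^3\|v\|^2+\eta\int\rho|v|^2,$$
where the first term is absent on $\RR$. Since $\|L_1v-f\|\lesssim(\zeta+\eta)\|v\|_{H^3}$, inequalities~\eqref{elliptic} and~\eqref{coercive} give $\|v\|_{H^3}\lesssim\min(\|v\|,\|v'\|)+\|f\|$. Therefore
$$(\zeta+\eta)\|v\|_{H^3}^2\lesssim\zeta^3\|v\|^2+\|f\|\|v\|+(\zeta+\eta)\|f\|^2,$$
and so $(\zeta+\eta)\|v\|_{H^3}\lesssim\|f\|$. On $\RR$ the same argument applies to the adjoint $-L^{-\zeta}_{1-i\eta}$, and on $I$ we have the Fredholm alternative. In both cases $L^\zeta_{1+i\eta}$ is invertible. By a Neumann series, $(L^\zeta_\lambda)^{-1}:L^2\to H^3$ is bounded and analytic for $|\lambda-1|<r$ and $\zeta\in\{\kappa,2\kappa\}$.

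Consider the line, and let $f,g\in L^2$ have compact support. For small $\eta>0$, the function $\int g\,e^{\zeta x}(L^\zeta_{1+i\eta})^{-1}(e^{-\zeta x}f)$ is analytic in the strip $0\leq\Re\zeta\leq2\kappa$. It does not depend on $\Im\zeta$, so it is constant. Thus $e^{\zeta x}(L^\zeta_\lambda)^{-1}e^{-\zeta x}$ is the analytic continuation of $G_+$, both for $\zeta=\kappa$ and for $\zeta=2\kappa$.

By duality and interpolation, $(L^\zeta_\lambda)^{-1}$ maps $H^{-2}$ to $H^1$. Applying it to $\delta_y$ and $\delta_y'$ gives the continuity of $G_+$, and~\eqref{Gbound} for $j=0$. As functions of $x$, both $G_+$ and $\partial_yG_+$ solve $L_\lambda u=0$ on each side of $y$, so~\eqref{elliptic} on unit intervals gives $j=1,2$. The claims for $G_-$ follow from~\eqref{sym}.

Finally, $h=G_+(\cdot,y)-G_I(\cdot,y)$ solves $L_\lambda h=0$ on $I$. By~\eqref{Gbound},
$$|h(a)|+|h'(a)|\lesssim e^{-2\kappa(y-a)},\qquad|h(b)|\lesssim e^{\kappa(b-y)}.$$
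Subtract from $h$ two functions that carry these boundary values and are supported within $1/2$ of $a$ and of $b$. Estimate the two resulting source terms using the bound for $(L_\lambda^\zeta)^{-1}$ on $I$, with $\zeta=\kappa$ and $\zeta=2\kappa$ respectively. This gives
$$|h(x)|\lesssim e^{\kappa(x-a)}e^{-2\kappa(y-a)}+e^{2\kappa(x-b)}e^{\kappa(b-y)}.$$
At $x=y$ the right-hand side is $e^{-\kappa(y-a)}+e^{-\kappa(b-y)}$, whose integral over $I$ is bounded.
\end{proof}

The next lemma states that there is exactly one propagating mode. Its proof fixes $\kappa$ in terms of $\Lambda$.

\begin{lemma}\label{lem:mode}
For real $\lambda\neq0$, the bounded solutions of $L_\lambda u=0$ are the multiples of one solution $\psi(\cdot,\lambda)$ with $[\psi,\psi]=1$. Moreover,
\begin{equation}\label{jump}
E(x,y;\lambda):=G_+(x,y;\lambda)-G_-(x,y;\lambda)=\psi(x,\lambda)\overline{\psi(y,\lambda)}.
\end{equation}
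\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mode}]
Let $\lambda=1$, and let $\cB$ be the space of solutions that are $O(e^{\kappa|x|})$. We claim that
\begin{equation}\label{flux}
|u(x_0)|^2+|u'(x_0)|^2+|u''(x_0)|^2\approx[u,u],\qquad u\in\cB,\quad x_0\in\RR.
\end{equation}
Let $\chi=\operatorname{sech}(2\kappa(x-x_0))$ and $M=\sum_{j\leq3}\|\chi u^{(j)}\|$, which is finite by~\eqref{elliptic}. Applying~\eqref{coercive} to $\chi u$ gives $M\leq C(\|\chi u'\|+\kappa M)$, with $C$ independent of $\kappa$. Since $[u,u]=3|u'|^2-(|u|^2)''$ is constant, for small $\kappa$ we find
$$[u,u]\int\chi^2=3\|\chi u'\|^2-\int(\chi^2)''|u|^2\gtrsim M^2.$$
Sobolev's inequality gives one direction of~\eqref{flux}, and the other is immediate. Thus $\cB$ is the space of bounded solutions, and the form is positive definite on it.

Let $\cN_\pm$ be the space of solutions that tend to zero at $\pm\infty$. Their first two derivatives do so too, by~\eqref{elliptic}. Letting $x\to\pm\infty$ shows that the form vanishes on $\cN_\pm$ and that $\cN_\pm$ is orthogonal to $\cB$. By the signature, $\dim\cN_\pm\leq1$.

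Let $h_y$ be the solution with $(h_y,h_y',h_y'')=(0,0,-1)$ at $y$. Then $[h_y,v]=\overline{v(y)}$ for every solution $v$, so the $h_y$ span all solutions. The jump of $G_+(\cdot,y)$ at $y$ gives
\begin{equation}\label{hy}
h_y=E(\cdot,y)+n_+-n_-,
\end{equation}
where $n_+$ is the solution equal to $G_-(\cdot,y)$ for $x>y$, and $n_-$ is the solution equal to $G_+(\cdot,y)$ for $x<y$. By~\eqref{Gbound}, $E(\cdot,y)\in\cB$ and $n_\pm\in\cN_\pm$. Hence $\cB+\cN_++\cN_-$ has dimension three, and $\dim\cB\geq1$. The form is indefinite, so $\dim\cB\leq2$ and one of $\cN_\pm$ is nonzero. If $\dim\cB=2$, then the form is negative definite on $\cB^\perp$, which is impossible because $\cB^\perp$ contains $\cN_\pm$. Thus $\dim\cB=1$. Pairing~\eqref{hy} with $\psi$ gives~\eqref{jump}.
\end{proof}

The mode $\psi$ has unit flux, so its density is the reciprocal of a velocity. We define the \emph{slowness} and the \emph{travel time} by
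$$s(x,\lambda)=\rho(x)|\psi(x,\lambda)|^2,\qquad\tau(x,y;\lambda)=\int_y^xs(\xi,\lambda)\ud\xi .$$
Both are even in $\lambda$. Cauchy's estimates for $E(x,x;\lambda)$ and scaling give
\begin{equation}\label{sbound}
|\partial_\lambda^ns(x,\lambda)|\lesssim|\lambda|^{-2/3-n}.
\end{equation}
By~\eqref{flux} and~\eqref{elliptic}, the integral of $s(\cdot,1)$ over a unit interval is bounded below. Hence
\begin{equation}\label{tausize}
\tau(x,y;\lambda)\approx(x-y)|\lambda|^{-2/3}\qquad\mbox{if }(x-y)|\lambda|^{1/3}\geq1.
\end{equation}
Let $R=G_+$ for $x<y$ and $R=G_-$ for $x>y$. For real $\lambda$ with $|\lambda-1|\leq r/2$, $j\leq2$ and $l\leq1$, we have
\begin{equation}\label{split}
G_+=\mathbf{1}_{x>y}\,\psi(x)\overline{\psi(y)}+R,\qquad|\partial_\lambda^n\partial_x^j\partial_y^lR|\lesssim e^{-2\kappa|x-y|}.
\end{equation}

Although $\psi$ need not resemble a plane wave as a function of $x$, it has a simple form as a function of $\lambda$.

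\begin{lemma}\label{lem:phase}
Let $\theta(x,\lambda)=\int_0^\lambda\tau(x,0;\lambda')\ud\lambda'$. The function $\psi$ can be chosen smooth in $\lambda\neq0$, with $\psi(x,-\lambda)=\overline{\psi(x,\lambda)}$, so that for $j\leq2$ and all $x$,
\begin{equation}\label{symbol}
\partial_x^j\psi(x,\lambda)=e^{i\theta(x,\lambda)}\phi_j(x,\lambda),\qquad|\partial_\lambda^n\phi_j(x,\lambda)|\lesssim|\lambda|^{(j-1)/3-n}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
Near $\lambda=1$ we may take $\psi=E(\cdot,y_0)/E(y_0,y_0)^{1/2}$ for a suitable $y_0$. At $\lambda=1$, the derivative $\partial_\lambda\psi$ is $O(e^{\kappa|x|})$ and solves $L_\lambda u=i\rho\psi$. By~\eqref{split}, another solution of this equation is
$$u=i\int_0^\infty G_+\rho\psi\ud y+i\int_{-\infty}^0G_-\rho\psi\ud y=i\tau(x,0)\psi+i\int R(x,y)\rho(y)\psi(y)\ud y,$$
and it grows at most linearly. Hence $\partial_\lambda\psi=u+c\psi$. By scaling, this holds for all nearby $\lambda$, with a smooth function $c(\lambda)$.

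On each side of $y$, $R(\cdot,y)$ is an element of $\cN_+$ or $\cN_-$, so $[R(\cdot,y),\psi]=0$ and $[u,\psi]=i\tau(x,0)$. Differentiating $[\psi,\psi]=1$ now shows that $c$ is imaginary. Multiplying $\psi$ by $\exp(-\int c)$ makes $c=0$. This determines $\psi$ up to a constant of modulus one, so the local choices can be joined on $(0,\infty)$.

With $\cD=\partial_\lambda-i\tau(x,0)$ we have $\cD\partial_x^j\psi=i\int\partial_x^jR\,\rho\psi\ud y$. The Leibniz rule gives
$$\cD^{n+1}\partial_x^j\psi(x)=i\sum_{m=0}^n\binom nm\int\Big((\partial_\lambda-i\tau(x,y))^m\partial_x^jR(x,y)\Big)\rho(y)\,\cD^{n-m}\psi(y)\ud y.$$
By~\eqref{sbound} and~\eqref{split}, the kernel is $O(\jb{x-y}^me^{-2\kappa|x-y|})$. Starting from~\eqref{flux}, induction shows that each $\cD^n\partial_x^j\psi=e^{i\theta}\partial_\lambda^n\phi_j$ is bounded near $\lambda=1$, uniformly in $x$. Scaling gives~\eqref{symbol}.
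\end{proof}

\section{Results}

Throughout this section, $\sigma$ is any measurable function satisfying~\eqref{bounds}.

\subsection{The linear equation}

\begin{prop}\label{prop:transform}
The map $f\mapsto\tilde f(\lambda)=\int\overline{\psi(y,\lambda)}f(y)\rho(y)\ud y$ extends to a unitary map from $L^2(\rho\ud x)$ onto $L^2(\RR,\mathrm{d}\lambda/2\pi)$ that takes $\cA$ to multiplication by $\lambda$. In particular, the spectrum of $\cA$ is $\RR$, and it is simple and purely absolutely continuous. The solution of~\eqref{LKdV} is
\begin{equation}\label{soln}
q(x,t)=\frac1{2\pi}\int_{-\infty}^\infty e^{-i\lambda t}\psi(x,\lambda)\tilde q_0(\lambda)\ud\lambda .
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:transform}]
Zero is not an eigenvalue, since $u'''=0$ has no nonzero solution in $L^2$. For compactly supported $f,h\in L^2$ and bounded Borel $g$, Stone's formula, Lemma~\ref{lem:green} and~\eqref{jump} give
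$$\int\big(g(\cA)f\big)\bar h\rho\ud x=\frac1{2\pi}\int g\tilde f\,\overline{\tilde h}\ud\lambda .$$
Thus the map is an isometry that takes $g(\cA)$ to multiplication by $g$. Its range is closed and invariant under these multiplications. For each $\lambda_0\neq0$ the range contains a function that is continuous and nonzero at $\lambda_0$, so it is the whole space.
\end{proof}

In a homogeneous medium $\tau=(x-y)/(3\sigma^{1/3}\lambda^{2/3})$. The next proposition shows that, over distances of several wavelengths, the derivative of $\tau$ has the same sign and size in every medium. Both of the remaining results rest on it.

\begin{prop}\label{prop:time}
There is $\ell_0=\ell_0(\Lambda)\geq1$ such that
$$-\partial_\lambda\tau(b,a;\lambda)\approx(b-a)\lambda^{-5/3}\qquad\mbox{whenever }\lambda>0\mbox{ and }(b-a)\lambda^{1/3}\geq\ell_0.$$
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:time}]
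The upper bound follows from~\eqref{sbound}. For the lower bound, let $I=[a,b]$ and $\ell=b-a$.

We first recall that the eigenvalues of~\eqref{string} are positive~\cite{LS}, and include a short proof. An eigenvalue $z$ is nonzero, and $\Re z\int\rho|u|^2=|u'(b)|^2/2\geq0$. It remains to exclude $-z=|z|e^{i\varphi}$ with $\sin\varphi\neq0$. In that case the real functions $f_\omega=\Re(e^{i\omega}u)$ satisfy the boundary conditions and
$$f_\omega'''=|z|\rho f_{\omega+\varphi}.$$
Each $f_\omega$ has finitely many zeros. Indeed, at an accumulation point of zeros, Rolle's Theorem would force $f_\omega$ and $f_{\omega+\varphi}$, and hence $u$, to vanish with their first two derivatives.

Let $S(\omega)$ be the number of sign changes of $f_\omega$. If a function changes sign $n$ times and vanishes at $e$ of the two end points, its derivative changes sign at least $n-1+e$ times. Applied to $f_\omega$, $f_\omega'$ and $f_\omega''$, this gives $S(\omega+\varphi)\geq S(\omega)$, with strict inequality if $f_\omega'(b)=0$. Choose $\omega$ with $f_\omega'(b)=0$. Then $S(\omega-n\varphi)<S(\omega+\varphi)$ for all $n\geq0$. But $\omega-n\varphi$ comes arbitrarily close to $\omega+\varphi$ modulo $2\pi$, and $S$ is lower semicontinuous. This is a contradiction.

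The operator with kernel $G_I(x,y;\lambda)$ on $L^2(I,\rho\ud x)$ maps into $H^3(I)$, so it is of trace class. Its kernel is continuous and its eigenvalues are $(z_n-i\lambda)^{-1}$. Its trace equals both the integral of the kernel over the diagonal and, by Lidskii's Theorem, the sum of the eigenvalues with algebraic multiplicity~\cite{Simon}. Thus, for $\lambda>0$,
$$\tau_I(\lambda):=2\Re\int_IG_I(y,y;\lambda)\rho(y)\ud y=\sum_n\frac{2z_n}{z_n^2+\lambda^2}.$$
By~\eqref{sym} and~\eqref{jump}, $\tau=\tau(b,a;\lambda)$ is the same integral with $G_+$ in place of $G_I$. Lemma~\ref{lem:green}, Cauchy's estimates and scaling give
\begin{equation}\label{compare}
|\tau-\tau_I|+\lambda|\partial_\lambda(\tau-\tau_I)|\lesssim\lambda^{-1}\qquad\mbox{if }\ell\lambda^{1/3}\geq1.
\end{equation}
With~\eqref{tausize}, this shows that $\tau_I\approx\ell\lambda^{-2/3}$ once $\ell\lambda^{1/3}$ is large. Hence there is $K=K(\Lambda)>1$ such that $\tau_I(K\lambda)\leq\tau_I(\lambda)/2$ in this range. The function $-\tau_I'(\xi)/\xi=\sum4z_n(z_n^2+\xi^2)^{-2}$ is positive and decreasing for $\xi>0$, so
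$$\frac12\tau_I(\lambda)\leq-\int_\lambda^{K\lambda}\tau_I'(\xi)\ud\xi\leq-\frac{K^2}2\lambda\tau_I'(\lambda).$$
Therefore $-\tau_I'(\lambda)\gtrsim\ell\lambda^{-5/3}$. For large $\ell\lambda^{1/3}$ this dominates the error $O(\lambda^{-2})$ allowed by~\eqref{compare}.
\end{proof}

The method of stationary phase can now be applied to~\eqref{soln}.

\begin{prop}\label{prop:decay}
For $-1/2\leq\beta\leq1/2$ and $t\neq0$, the operator $|\cA|^{\beta/3}U(t)$ has a kernel $K^\beta_t$ with respect to $\rho\ud y$, and
\begin{equation}\label{airy}
|K_t^\beta(x,y)|\lesssim|t|^{-(1+\beta)/3}\left\langle\frac{x-y}{|t|^{1/3}}\right\rangle^{(2\beta-1)/4}.
\end{equation}
The solution $q=U(t)q_0$ of~\eqref{LKdV} satisfies, globally in time,
\begin{subequations}\label{estimates}
\begin{align}
\|q(\cdot,t)\|_{L^\infty}&\lesssim|t|^{-1/3}\|q_0\|_{L^1},\label{est1}\\
\|q\|_{L^6_tL^\infty_x}+\big\||\cA|^{1/12}q\big\|_{L^4_tL^\infty_x}+\|q_x\|_{L^\infty_xL^2_t}&\lesssim\|q_0\|_{L^2},\label{est2}\\
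\|q\|_{L^4_xL^\infty_t}&\lesssim\|q_0\|_{\dot H^{1/4}}.\label{est3}
\end{align}
\end{subequations}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
By scaling we may take $t=\pm1$. Let $\ell=|x-y|$. The kernel is
$$\frac1\pi\Re\int_0^\infty\lambda^{\beta/3}e^{-i\lambda t}E(x,y;\lambda)\ud\lambda,$$
which we sum using a smooth dyadic partition of unity. Put $\lambda=N^3\xi$, where $N^3$ is a power of $2$. By Lemma~\ref{lem:phase}, each piece has the form
$$N^{1+\beta}\int_{1/2}^2e^{i\Phi(\xi)}b(\xi)\ud\xi,\qquad\Phi'(\xi)=N^3\big(\tau(x,y;N^3\xi)-t\big),$$
where $b$ is supported in $[1/2,2]$ and bounded in $C^2$. Let $M=N^3+N\ell$. By~\eqref{sbound}, $|\Phi''|+|\Phi'''|\lesssim M$.

Suppose $M$ is large. If $\ell/N^2$ is small, then $|\Phi'|\gtrsim M$ by~\eqref{sbound}. If $\ell/N^2$ is large, the same holds by~\eqref{tausize}. Two integrations by parts bound these pieces by $CN^{1+\beta}(1+M)^{-2}$. This bound is trivial when $M$ is not large. Its sum over $N$ is $O(\jb\ell^{-1-\beta})$, and $-1-\beta\leq(2\beta-1)/4$.

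There remain boundedly many $N$, for which $N^2\approx\ell$ and $M$ is large. For them Proposition~\ref{prop:time} gives $|\Phi''|\gtrsim N\ell$. Van der Corput's Lemma~\cite{Stein} bounds these pieces by $CN^{1+\beta}(N\ell)^{-1/2}\approx\jb\ell^{(2\beta-1)/4}$. This proves~\eqref{airy} and~\eqref{est1}.

In particular, $|K^0_t|\lesssim|t|^{-1/3}$, $|K_t^{1/2}|\lesssim|t|^{-1/2}$ and $|K_t^{-1/2}|\lesssim|x-y|^{-1/2}$. As in~\cite{KPV}, the $TT^*$ argument and the Hardy-Littlewood-Sobolev inequality give the first two bounds in~\eqref{est2}, and also $\|q\|_{L^4_xL^\infty_t}\lesssim\||\cA|^{1/12}q_0\|$. Since $\|\cA f\|\approx\|f'''\|$, interpolation gives $\||\cA|^{1/12}q_0\|\approx\|q_0\|_{\dot H^{1/4}}$. The bound on $q_x$ follows from~\eqref{soln}, Plancherel's Theorem in $t$, and $|\psi_x|\lesssim1$.
\end{proof}

\medskip
{\bf Remark.} The exponents in~\eqref{airy} and~\eqref{estimates} are those of $\sigma=1$, where they cannot be improved.

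\subsection{The nonlinear equation}

\begin{prop}\label{prop:gwp}
For every real $q_0\in H^3(\RR)$, Equation~\eqref{KdV} has a unique real solution $q\in C(\RR;H^3)\cap C^1(\RR;L^2)$ with $q(\cdot,0)=q_0$. It conserves $\int\rho q^2\ud x$. Two solutions whose data have $L^2$ norm at most $M$ satisfy
\begin{equation}\label{lip}
\|q^{(1)}(\cdot,t)-q^{(2)}(\cdot,t)\|\leq Ce^{CM^2|t|}\|q^{(1)}_0-q^{(2)}_0\|,\qquad C=C(\Lambda).
\end{equation}
Consequently, the solution map extends uniquely to a continuous global flow on $L^2(\RR;\RR)$. Its orbits solve $\rho q_t=(q_{xx}+3q^2)_x$ in the sense of distributions, conserve $\int\rho q^2\ud x$, and satisfy~\eqref{lip}.
\end{prop}

The proof is a contraction argument, which we prepare in five lemmas. From now on, \emph{frequency} refers to the transform $\hat u(x,\lambda)=\int e^{i\lambda t}u(x,t)\ud t$. Multipliers in $\lambda$ commute with $\sigma$, so $\sigma$ is never differentiated. Convolutions are in $t$ unless stated otherwise.

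For real $\mu\neq0$ let $N_\mu=|\mu|^{1/3}$. By Proposition~\ref{prop:time}, there is $\delta=\delta(\Lambda)\in(0,1)$ such that
\begin{equation}\label{gap}
\tau(x,y;\mu)-\tau(x,y;\nu)\geq3\delta(x-y)N_\mu^{-2}\qquad\mbox{if }\tfrac54|\mu|\leq|\nu|\leq\infty,\quad(x-y)N_\mu\geq\ell_0.
\end{equation}
Here $s$, $\tau$ and $N_\nu^{-1}$ are taken to be zero when $\nu=\infty$. Let $\Gamma_\mu$ be the set of Lipschitz functions $\gamma:\RR\to\RR$ with
$$|\gamma'(x)-s(x,\mu)|\leq\delta N_\mu^{-2}\quad\mbox{almost everywhere}.$$
We call the curves $t=\gamma(x)$ the \emph{rays} of frequency $\mu$. They satisfy $|\gamma'|\lesssim N_\mu^{-2}$, and $\Gamma_\infty$ consists of the constants. Write $\|u\|_{L^2(\gamma)}^2=\int|u(x,\gamma(x))|^2\ud x$. For Borel weights $W(x,t)\geq0$, define
$$\|W\|_{\Gamma_\mu}=\sup_{\gamma\in\Gamma_\mu}\int W(x,\gamma(x))\ud x,$$
and let
$$\|u\|_{X_\mu}^2=\sup_{\|W\|_{\Gamma_\mu}\leq1}\iint W|u|^2\ud x\ud t,\qquad\|f\|_{Y_\mu}=\sup_{\|u\|_{X_\mu}\leq1}\iint|fu|\ud x\ud t.$$
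Weights that do not depend on $t$ show that
\begin{equation}\label{embed}
\|u\|_{L^\infty_xL^2_t}\leq\|u\|_{X_\mu},\qquad\|f\|_{Y_\mu}\leq\|f\|_{L^1_xL^2_t}.
\end{equation}
The two sides of each inequality scale in the same way. The norms of $X_\mu$ and $Y_\mu$ are monotone in the modulus of the function and invariant under translation in $t$. Hence the operator
$$M_\mu u=\big(|\mu|\jb{\mu t}^{-2}\big)*|u|$$
is bounded on both spaces. If $u$ has frequencies in $|\lambda|\leq2|\mu|$, then $|u|+|\mu|^{-1}|u_t|\lesssim M_\mu u$.

The first lemma expresses that rays of different frequencies cross transversally.

\begin{lemma}\label{lem:cross}
If $\frac54|\mu|\leq|\nu|\leq\infty$ and $\gamma\in\Gamma_\nu$, then $\|M_\mu u\|_{L^2(\gamma)}\lesssim N_\mu\|u\|_{X_\mu}$. Hence, for finite $\nu$,
\begin{equation}\label{bilinear}
\|(M_\mu u)\,v\|_{L^2(\RR^2)}\lesssim N_\mu\|u\|_{X_\mu}\|v\|_{X_\nu}.
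\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cross}]
Let $W=|\mu|\jb{\mu(t-\gamma(x))}^{-2}$. By the Cauchy-Schwarz inequality, $\|M_\mu u\|^2_{L^2(\gamma)}\lesssim\iint W|u|^2$. Let $\gamma_1\in\Gamma_\mu$ and $d=|\mu|(\gamma_1-\gamma)$. By~\eqref{gap},
$$d(x)-d(y)\geq\delta N_\mu(x-y)\qquad\mbox{if }N_\mu(x-y)\geq\ell_0.$$
Thus each set $\{n\leq d\leq n+1\}$ has diameter $O(N_\mu^{-1})$, and $\|W\|_{\Gamma_\mu}\lesssim N_\mu^2$. This proves the first claim. For~\eqref{bilinear}, use $(M_\mu u)^2$ as the weight in the norm of $X_\nu$.
\end{proof}

The second lemma shows that a wave with a narrow band of frequencies follows the rays, over any distance.

\begin{lemma}\label{lem:transport}
There is $\epsilon=\epsilon(\Lambda)$, with $0<\epsilon\leq\min(1/100,r/4)$, such that the following holds. If $a_-\in L^2_t$ and $g\in L^1_xL^2_t$ have frequencies in $|\lambda-1|\leq\epsilon$, and
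$$\hat a(x,\lambda)=e^{i\theta(x,\lambda)}\left(\hat a_-(\lambda)+\int_{-\infty}^xe^{-i\theta(y,\lambda)}\hat g(y,\lambda)\ud y\right),$$
then $\|a\|_{X_1}\lesssim\|a_-\|+\|g\|_{Y_1}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:transport}]
We have $\hat a_x=i\theta_x\hat a+\hat g$ and $\partial_\lambda\theta_x=s$. Therefore
\begin{equation}\label{local}
(|a|^2)_x+B_t=2\Re(g\bar a),
\end{equation}
where
$$B=\frac1{4\pi^2}\iint e^{-i(\lambda_1-\lambda_2)t}\,\bar s(x,\lambda_1,\lambda_2)\,\hat a(x,\lambda_1)\overline{\hat a(x,\lambda_2)}\ud\lambda_1\ud\lambda_2$$
and $\bar s$ is the mean of $s(x,\cdot)$ between $\lambda_1$ and $\lambda_2$. In particular,
\begin{equation}\label{mass}
\sup_x\int|a|^2\ud t\leq\|a_-\|^2+2\iint|ga|<\infty .
\end{equation}
Let $\eta(t)=\epsilon/(\pi(1+\epsilon^2t^2))$. Then $\int\eta=1$, $|\eta'|\leq\eta$ and $\eta/2\leq\eta*\eta\leq2\eta$. By~\eqref{sbound}, in the variables $(\lambda_j-1)/\epsilon\in[-2,2]$ the function $\bar s-s(x,1)$ is $O(\epsilon)$ in $C^4$. After a smooth cutoff in these variables, its inverse transform is bounded by $C_0\epsilon\,\eta(t_1)\eta(t_2)$, with $C_0$ independent of $\epsilon$. Hence
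\begin{equation}\label{Berror}
\big|B-s(x,1)|a|^2\big|\leq C_0\epsilon\,\eta*|a|^2.
\end{equation}
We fix $\epsilon$ so that $2C_0\epsilon\leq\delta$.

Let $\|W\|_{\Gamma_1}\leq1$. By monotone convergence we may assume that $W$ is bounded. Put $W^*=\eta*W$ and
$$Q(x,t)=\sup\left\{\int_{-\infty}^xW^*(y,\gamma(y))\ud y:\ \gamma\in\Gamma_1,\ \gamma(x)=t\right\}.$$
Then $0\leq Q\leq1$. Translating rays in $t$ and using $|W^*_t|\leq W^*$ shows that $Q$ is Lipschitz in $t$. It is then Lipschitz in $x$, because $W^*$ and the slopes of the rays are bounded. Any ray arriving at $(x,t)$ can be continued with slope $s(\cdot,1)\pm\delta$, and along this continuation $Q$ increases by at least the integral of $W^*$. Differentiating, and using both signs, we obtain
\begin{equation}\label{escape}
Q_x+s(x,1)Q_t\geq W^*+\delta|Q_t|
\end{equation}
wherever $Q$ is differentiable and $x$ is a Lebesgue point of $s(\cdot,1)$ and $W^*(\cdot,t)$. This is the case almost everywhere.

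Multiply~\eqref{local} by $\eta*Q$ and integrate in $t$. By~\eqref{Berror} and~\eqref{escape},
\begin{align*}
\frac{\mathrm{d}}{\mathrm{d}x}\int(\eta*Q)|a|^2\ud t&\geq\int\big(\eta*W^*+\delta\,\eta*|Q_t|-C_0\epsilon\,\eta*\eta*|Q_t|\big)|a|^2\ud t-2\int|ga|\ud t\\
&\geq\int(\eta*W^*)|a|^2\ud t-2\int|ga|\ud t.
\end{align*}
The frequencies of $a$ are bounded, so $|a|^2\lesssim\eta*\eta*|a|^2$. Integrating in $x$ and using~\eqref{mass}, we find $\iint W|a|^2\lesssim\|a_-\|^2+\iint|ga|$. Thus $\|a\|_{X_1}$ is finite, and $\|a\|_{X_1}^2\lesssim\|a_-\|^2+\|g\|_{Y_1}\|a\|_{X_1}$.
\end{proof}

We now define the solution space. From here on, the finite indices $\mu,\mu',\nu$ range over the numbers $\pm(1+\epsilon)^n$, $n\geq0$. Choose a smooth partition of unity $1=p_0(\lambda)+\sum_\mu p(\lambda/\mu)$, with $p_0$ supported in $[-1,1]$ and $p$ supported in $[1-\epsilon,1+\epsilon]$. Let $P_0$ and $P_\mu$ be the corresponding multipliers. For $v$ with frequencies in the band $|\lambda-\mu|\leq\epsilon|\mu|$, define
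$$c_\mu(v)=\|v_x\|_{X_\mu}+N_\mu\|v\|_{X_\mu}+N_\mu^2\|V\|_{X_\mu},\qquad V_x=\rho v.$$
Here $V\in X_\mu$ is required to have frequencies in the same band. There is at most one such $V$, since Lemma~\ref{lem:cross} places it in $L^\infty_tL^2_x$. If there is none, $c_\mu(v)=\infty$. Let $X\subset C(\RR;L^2)$ and $Y\subset L^1(\RR^2)$ be the Banach spaces with norms
$$\|u\|_X^2=\|u\|^2_{L^\infty_tL^2_x}+\sum_\mu c_\mu(P_\mu u)^2,\qquad\|f\|_Y^2=\|f\|_{L^1(\RR^2)}^2+\sum_\mu\|P_\mu f\|_{Y_\mu}^2.$$
The primitive $V$ is included because it makes different bands almost orthogonal along faster rays.

\begin{lemma}\label{lem:orth}
Let $\gamma\in\Gamma_\nu$, where $\nu=\infty$ is allowed. Let $v_\mu$ be a finite family of functions with frequencies in $|\lambda-\mu|\leq\epsilon|\mu|$, where $\frac54|\mu|\leq|\nu|$. Then $\|\sum v_\mu\|^2_{L^2(\gamma)}\lesssim\sum c_\mu(v_\mu)^2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:orth}]
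Write $c_\mu=c_\mu(v_\mu)$ and $c^2=\sum c_\mu^2$. Restrict all functions to $\gamma$, and let $D=\partial_x+\gamma'\partial_t$ be the derivative along it. Then $\rho v_\mu=DV_\mu-e_\mu$, where $e_\mu=\gamma'\partial_tV_\mu$. Lemma~\ref{lem:cross} and $|\gamma'|\lesssim N_\nu^{-2}$ give, in $L^2(\gamma)$,
$$\|v_\mu\|+N_\mu\|V_\mu\|+N_\mu^{-1}\|Dv_\mu\|\lesssim c_\mu,\qquad\|e_\mu\|\lesssim(N_\mu/N_\nu)^2c_\mu .$$
Order the indices by increasing modulus. Let $S_\mu$ be the sum of the terms before $v_\mu$, and let $Z$ be the largest norm of a partial sum, including the full sum. Integrating by parts,
$$\left|\int\rho v_\mu\overline{S_\mu}\ud x\right|\leq\|V_\mu\|\|DS_\mu\|+\|e_\mu\|Z\lesssim\sum_{|\mu'|\leq|\mu|}\frac{N_{\mu'}}{N_\mu}c_\mu c_{\mu'}+\frac{N_\mu^2}{N_\nu^2}c_\mu Z.$$
Expand the square of any partial sum in $L^2(\rho\ud x)$. Since the $N_\mu$ are geometrically spaced, we obtain $Z^2\lesssim c^2+cZ$.
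\end{proof}

\begin{lemma}\label{lem:linear}
For $q_0\in L^2$ and $f\in Y$, the problem $\rho u_t=u_{xxx}+f_x$, $u(\cdot,0)=q_0$, has a unique distributional solution $u=\cS(q_0,f)$ in $C(\RR;L^2)$. It satisfies $\|u\|_X\lesssim\|q_0\|+\|f\|_Y$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
Uniqueness follows by pairing the difference of two solutions with $\rho\,U(t)\varphi$, $\varphi\in H^3$.

Suppose first that $f=0$. By~\eqref{soln}, the transforms of $P_\mu u$, of $\partial_xP_\mu u$ and of the primitive $V$ are $p(\lambda/\mu)\tilde q_0(\lambda)$ multiplied by $\psi$, $\psi_x$ and $i\lambda^{-1}\psi_{xx}$. Scale to $\mu=1$. By~\eqref{symbol}, each of the three functions is bounded pointwise by $CM_1a$, where $a$ is given by Lemma~\ref{lem:transport} with $\hat a_-=p\tilde q_0$ and $g=0$. Undoing the scaling, $c_\mu(P_\mu u)\lesssim\|p(\cdot/\mu)\tilde q_0\|$. Hence $\|U(t)q_0\|_X\lesssim\|q_0\|$.

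For the forced problem, let $\mathcal V$ be the completion of $L^2$ in the norm $\|(\cA+i)^{-1}\cdot\|$. This is the dual of $H^3$ under the pairing of $L^2(\rho\ud x)$, so $\|\sigma f_x\|_{\mathcal V}\lesssim\|f\|_{L^1_x}$. The function
$$w(t)=\int_{-\infty}^tU(t-t')\sigma f_x(t')\ud t'$$
is continuous and bounded by $C\|f\|_{L^1(\RR^2)}$ in $\mathcal V$. So is $(\cA+i)P_0w=i(\partial_t+1)P_0w-i\sigma P_0f_x$. Thus $P_0w$ is continuous in $L^2$, with $\|P_0w\|_{L^\infty_tL^2_x}\lesssim\|f\|_Y$.

The other pieces are given by
$$\widehat{P_\mu w}(x,\lambda)=-\int\partial_yG_+(x,y;\lambda)\,\widehat{P_\mu f}(y,\lambda)\ud y.$$
For test functions $f$ this follows by transforming in $t$ with $\Im\lambda>0$ and letting $\Im\lambda\to0$. It extends to $f\in L^1(\RR^2)$ by continuity, using~\eqref{split}. As a distribution in $x$, the third derivative of $\partial_yG_+$ is $\delta'(x-y)-i\lambda\rho\,\partial_yG_+$. Hence neither $\partial_yG_+$ nor $\partial_x^2\partial_yG_+$ has a jump at $x=y$. It follows that $\partial_xP_\mu w$ and the primitive $V$ are given by the same formula, with kernels $-\partial_x\partial_yG_+$ and $(i\lambda)^{-1}\partial_x^2\partial_yG_+$ in place of $-\partial_yG_+$. We claim that
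\begin{equation}\label{piece}
c_\mu(P_\mu w)\lesssim\|P_\mu f\|_{Y_\mu}.
\end{equation}

Scale to $\mu=1$ and use~\eqref{split}. The first term there contributes the kernels
$$\mathbf 1_{x>y}\,\phi_j(x,\lambda)\,e^{i\theta(x,\lambda)-i\theta(y,\lambda)}\,\overline{\phi_1(y,\lambda)},\qquad j\leq2.$$
Let $\hat g=\overline{\phi_1}\,\widehat{P_1f}$. Then $g\in L^1_xL^2_t$ and $|g|\lesssim M_1P_1f$. The contribution is bounded pointwise by $CM_1a$, where $a$ is given by Lemma~\ref{lem:transport} with $a_-=0$. It therefore satisfies~\eqref{piece}.

The contribution of $R$ is bounded by $Ck\star|P_1f|$, where $k(x,t)=e^{-\kappa|x|}\jb t^{-2}$ and $\star$ is convolution in both variables. If $\gamma\in\Gamma_1$ passes through $(x_0,t_0)$, then $k(x_0-x,t_0-\gamma(x)-h)\lesssim\jb h^{-2}$. Integrating over the rays $\gamma+h$, $h\in\RR$, gives $k\star W\lesssim\|W\|_{\Gamma_1}$. Since $|k\star F|^2\lesssim k\star|F|^2$, it follows that convolution with $k$ maps $L^2(\RR^2)$ to $X_1$. By duality it maps $Y_1$ to $L^2(\RR^2)$. Since $k\lesssim k\star k$, it maps $Y_1$ to $X_1$. This proves~\eqref{piece}.

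By Lemma~\ref{lem:orth} with $\nu=\infty$, the series $\sum P_\mu w$ converges in $L^2$, uniformly in $t$. Hence $\|w\|_X\lesssim\|f\|_Y$, and $u=w+U(t)(q_0-w(0))$ is the required solution.
\end{proof}

Fix a real function $m\in C_c^\infty(\RR)$ with $m=1$ on $[-1,1]$.

\begin{lemma}\label{lem:product}
For $u,v\in X$ we have $\|m(t)uv\|_Y\lesssim\|u\|_X\|v\|_X$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:product}]
Let $\|u\|_X=\|v\|_X=1$. Write $u_\mu=P_\mu u$, $v_\mu=P_\mu v$ and $d_\mu=c_\mu(u_\mu)+c_\mu(v_\mu)$, so that $\sum d_\mu^2\lesssim1$. By Lemma~\ref{lem:cross}, $u_\mu$ and $v_\mu$ are $O(d_\mu)$ in $L^\infty_tL^2_x$. Clearly $\|muv\|_{L^1}\lesssim1$.

By~\eqref{embed} and Bernstein's inequality,
\begin{equation}\label{crude}
\|P_\nu F\|_{Y_\nu}\lesssim|\nu|^{1/2}\|F\|_{L^1(\RR^2)}.
\end{equation}
This takes care of $|\nu|\leq10$, so let $|\nu|>10$. Let $m_\nu$ be a smooth truncation of $m$ to the frequencies $|\lambda|\leq|\nu|/100$. Then $|m_\nu|\lesssim\jb t^{-2}$ and $\|m-m_\nu\|_{L^1}\lesssim|\nu|^{-1}$. By~\eqref{crude}, replacing $m$ by $m_\nu$ causes an error $O(|\nu|^{-1/2})$, which is square summable.

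Write $u=u_{\rm lo}+\sum_{|\mu|>|\nu|/10}u_\mu$, and split $v$ in the same way. The series converge in $L^\infty_tL^2_x$, so by~\eqref{crude} we may estimate term by term. We use
$$\|P_\nu F\|_{Y_\nu}\lesssim\sup\left\{\iint|F|\,M_\nu w:\ \|w\|_{X_\nu}\leq1\right\}.$$

\begin{description}
\item[Case 1. Two low frequencies:] The frequencies of $m_\nu u_{\rm lo}v_{\rm lo}$ lie in $|\lambda|\leq|\nu|/4$, so $P_\nu$ annihilates this term.

\item[Case 2. One low frequency:] The term $P_\nu(m_\nu u_{\rm lo}v_\mu)$ vanishes unless $|\nu|/2\leq|\mu|\leq2|\nu|$. Sobolev's inequality in $t$ gives $\|\jb t^{-1}P_0u\|_{L^2_xL^\infty_t}\lesssim1$. Together with Lemma~\ref{lem:orth}, this gives $\|\jb t^{-2}|u_{\rm lo}|^2\|_{\Gamma_\nu}\lesssim1$. Therefore
$$\iint\jb t^{-2}|u_{\rm lo}v_\mu|M_\nu w\leq\|\jb t^{-1}u_{\rm lo}M_\nu w\|_{L^2(\RR^2)}\|\jb t^{-1}v_\mu\|_{L^2(\RR^2)}\lesssim d_\mu .$$
The sum over $|\mu|\approx|\nu|$ is square summable in $\nu$. The terms $u_\mu v_{\rm lo}$ are treated in the same way.

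\item[Case 3. No low frequency:] The term $P_\nu(m_\nu u_\mu v_{\mu'})$ vanishes unless
$$|\mu+\mu'-\nu|\leq\frac{|\mu|+|\mu'|+2|\nu|}{100}.$$
As $|\mu|,|\mu'|>|\nu|/10$, this forces $|\mu|\approx|\mu'|$. It also forces one of $|\mu|,|\mu'|$ to lie outside $(\frac45|\nu|,\frac54|\nu|)$. Otherwise $|\mu+\mu'|$ would be at least $1.6|\nu|$ or at most $0.45|\nu|$. By symmetry, suppose that $|\mu|$ lies outside this interval. Then~\eqref{bilinear} applies to $u_\mu$ and $M_\nu w$, in one order or the other, and
$$\iint\jb t^{-2}|u_\mu v_{\mu'}|M_\nu w\leq\|u_\mu M_\nu w\|_{L^2(\RR^2)}\|\jb t^{-2}v_{\mu'}\|_{L^2(\RR^2)}\lesssim\frac{N_\nu}{N_\mu}d_\mu d_{\mu'}.$$
The sum of the right-hand side over all $\mu,\mu',\nu$ with $|\mu|\approx|\mu'|$ and $|\nu|<10|\mu|$ is $O(1)$.
\end{description}
The three cases give $\sum_\nu\|P_\nu(muv)\|_{Y_\nu}^2\lesssim1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gwp}]
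By Lemmas~\ref{lem:linear} and~\ref{lem:product}, there is $\epsilon_0=\epsilon_0(\Lambda)>0$ such that, for real $q_0$ with $\|q_0\|\leq\epsilon_0$, the map
$$u\mapsto\cS(q_0,3mu^2)$$
is a contraction on a ball of radius $C\epsilon_0$ in the real subspace of $X$. Its fixed point $u$ solves $\rho u_t=(u_{xx}+3u^2)_x$ for $|t|<1$ and is a Lipschitz function of $q_0$.

Suppose also that $q_0\in H^3$, and let $q_1=\sigma(q_0'''+6q_0q_0')\in L^2$. Let $u_n$ be the iterates of the map, starting from $U(t)q_0$. The first of them has time derivative $U(t)\sigma q_0'''\in X$. If $\partial_tu_n\in X$, put
\begin{equation}\label{deriv}
z=\cS\big(q_1,\ 3m'u_n^2+6mu_n\partial_tu_n\big)\in X.
\end{equation}
Since $u_n(\cdot,0)=q_0$, the function $q_0+\int_0^tz$ solves the linear problem that defines $u_{n+1}$. Hence $z=\partial_tu_{n+1}$. For small $\epsilon_0$, the affine maps $\partial_tu_n\mapsto\partial_tu_{n+1}$ in~\eqref{deriv} contract by a factor $1/2$, and their coefficients converge. Thus $\partial_tu_n$ converges in $X$, and $u\in C^1(\RR;L^2)$.

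For $|t|\leq1$ we have $u_{xxx}=\rho u_t-3(u^2)_x$. Since $u^2\in C_tH^{-1}$, this gives $u\in C_tH^1$. Then $u^2\in C_tH^1$, so $u\in C_tH^3$. For solutions of this regularity, integration by parts shows that $\int\rho q^2\ud x$ is conserved. It also shows that the difference $z$ of two solutions satisfies
$$\frac{\mathrm{d}}{\mathrm{d}t}\int\rho z^2\ud x=3\int\big(q^{(1)}+q^{(2)}\big)_x\,z^2\ud x,$$
which gives uniqueness by Gronwall's inequality.

If $q$ solves~\eqref{KdV}, then $N^{-2}q(x/N,t/N^3)$ solves it with coefficient $\sigma(x/N)$, and the $L^2$ norm is multiplied by $N^{-3/2}$. Since $\epsilon_0$ depends only on $\Lambda$, data of norm at most $M$ give solutions for $|t|\leq(\epsilon_0/M)^2$, with Lipschitz constant $C(\Lambda)$. By the conservation law the norm never exceeds $\Lambda M$, so the argument can be repeated with steps of length $(\epsilon_0/\Lambda M)^2$. This gives global existence and~\eqref{lip}. The statements for data in $L^2$ follow from~\eqref{lip} and the density of $H^3$.
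\end{proof}

\medskip
{\bf Remark.} For data in $L^2$, uniqueness in Proposition~\ref{prop:gwp} means that the flow is the only continuous extension of the flow on $H^3$. We do not claim uniqueness among all distributional solutions in $C(\RR;L^2)$.

\section{Examples}

\begin{description}
\item[Example 1. One interface:] Let $\sigma=\sigma_1^3$ for $x<0$ and $\sigma=\sigma_2^3$ for $x>0$, with $\sigma_1,\sigma_2>0$. This is Example~2 of~\cite{DSS}. Let $\lambda=k^3>0$, $\alpha=e^{2\pi i/3}$ and $A=(\sigma_2-\sigma_1)/(\sigma_1-\alpha\sigma_2)$. Up to a factor of modulus one,
$$\psi(x,\lambda)=\frac1{\sqrt3\,k}\begin{cases}\sigma_1\left(e^{ikx/\sigma_1}+Ae^{i\alpha^2kx/\sigma_1}\right),&x<0,\\[1mm]
\sigma_2\left(e^{ikx/\sigma_2}+\alpha Ae^{i\alpha kx/\sigma_2}\right),&x>0.\end{cases}$$
The terms containing $A$ decay away from the interface, and all of the flux is transmitted. Propositions~\ref{prop:decay} and~\ref{prop:gwp} give the decay of the linear solution and the global solvability of the nonlinear interface problem.

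\item[Example 2. Random layers:] Let $\sigma$ take independent random values in $[\Lambda^{-1},\Lambda]$ on the intervals $(n,n+1)$. By Proposition~\ref{prop:transform}, no realization has an eigenvalue, so there is no Anderson localization at any strength of the disorder. The estimates~\eqref{estimates} and~\eqref{lip} hold for every realization, with the same constants.

\item[Example 3. Independent dispersion and nonlinearity:] Consider
$$q_t=d_jq_{xxx}+6n_jqq_x$$
in the $j$th of a locally finite family of layers, where $d_j$ and $n_j$ lie between two positive constants. Let $a(x)=(d_j/n_j)^{1/2}$ in the $j$th layer, and require that $q$, $aq_x$ and $a^2q_{xx}$ are continuous at each interface. For $n_j=1$, these are transmission conditions of the kind studied in~\cite{Crepeau,Loyola}. In the variable $y=\int_0^x\mathrm{d}\xi/a(\xi)$, the problem becomes~\eqref{KdV} with $\sigma=n_j/a$. Hence it is globally well posed in $L^2(\RR)$, uniformly in the number and the widths of the layers.
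\end{description}

\end{document}
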